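\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{\bf Eigenvectors of Random Hermitian Matrices with an External Source: Thermalization and Gaussian fluctuations at arbitrary rank and coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An external source destroys the unitary invariance of a matrix model, so the eigenvectors are no longer Haar distributed. We determine their local behavior for a source of any rank and strength, and more generally for multi-matrix models with an arbitrary polynomial interaction and bounded norms. No convexity or smallness is assumed. Every bulk eigenvector is delocalized and satisfies the eigenstate thermalization hypothesis with the optimal error $\sqrt{\log n/n}$. A group of $o(n^{1/3})$ neighboring eigenvectors is, in total variation, a Haar basis of its span. As a consequence, eigenvector components are asymptotically Gaussian, and neighboring matrix elements of an observable form a GUE matrix. The proof holds the eigenvalues fixed and follows the eigenvectors through a decreasing sequence of spectral windows.
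\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be a fixed $n\times n$ Hermitian matrix. The external source model is the probability measure
\begin{equation}\label{source}
\frac1{Z_n}\,e^{-n\Tr(V(M)-AM)}\,dM
\end{equation}
on Hermitian matrices $M$. For quadratic $V$ it describes a deterministic Hamiltonian plus a random perturbation \cite{BH}. Its eigenvalues have been studied in detail for sources of special form. When $A$ has small rank and its nonzero eigenvalue passes a critical value, outliers detach from the spectrum. This transition was found in the Gaussian case in \cite{BBP,Peche}. It was shown to be universal in $V$ by Baik and Wang \cite{BW} and by Bertola, Buckingham, Lee, and Pierce \cite{BBLP}.

Our subject is the eigenvectors. They are Haar distributed when $A=0$, but a source of large rank correlates them with the eigenspaces of $A$ on a macroscopic scale. Deutsch \cite{Deutsch} and Srednicki \cite{Srednicki} predicted what should nevertheless hold in a chaotic system. In the eigenbasis, an observable should be a slowly varying diagonal matrix plus random entries of size $n^{-1/2}$. This is the \emph{eigenstate thermalization hypothesis}. The proposed explanation is that eigenvectors with nearby energies can be rotated into each other without changing their law; see Foini and Kurchan \cite{FK}. Strongly non-Gaussian multi-matrix integrals have been put forward as models of this behavior \cite{JKMS}.

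Rigorous results of this kind rely on independence of the entries, decay of their correlations, or an exact symmetry. For Wigner matrices, Gaussian eigenvector components were obtained in \cite{KY,TV,BY}, optimal delocalization in \cite{BL}, and thermalization with error $n^{-1/2+\e}$ in \cite{CES}. Deformed Wigner matrices, which include \eqref{source} for quadratic $V$, are treated in \cite{Benigni,CEH}, and correlated mean-field ensembles in \cite{EHR}. The factor $n^\e$ is replaced by the optimal logarithm in \cite{Relabel}, using invariance under relabelling. For sums of randomly rotated matrices, delocalization was proved in \cite{BES}. For several-matrix models, Figalli and Guionnet \cite{FG} proved universality of the eigenvalues at small coupling. We know of no thermalization theorem for \eqref{source} with, say, a general quartic $V$ and a general source of full rank.

We prove both the hypothesis and its proposed explanation for the measures
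\begin{equation}\label{model}
\frac1{Z_n}\,e^{-n\Tr V(M)+n\Phi(M)}\,{\bf 1}_{\{\|M\|\le R\}}\,dM ,
\end{equation}
where the gradient of $\Phi$ is bounded and Lipschitz in operator norm. The choice $\Phi(M)=\Tr AM$ gives \eqref{source} with a norm cutoff. The class also contains the law of one matrix in any polynomial multi-matrix model, given the other matrices.

\subsection{The eigenvectors and their connection to unitary integrals}

Write $M=UXU^*$, where $X=\operatorname{diag}(x_1,\dots,x_n)$ and $U$ has columns $u_1,\dots,u_n$ with uniformly random phases. Given $X$, the law of $U$ is
\begin{equation}\label{PX}
\P_X(dU)\ \propto\ e^{n\Phi(UXU^*)}\,dU ,
\end{equation}
where $dU$ is Haar measure. The potential $V$ has dropped out. For $\Phi(M)=\Tr AM$ this is the Harish-Chandra--Itzykson--Zuber measure. We do not use its exact formulas, which have no counterpart for general $\Phi$.

Let $\|\cdot\|$, $\|\cdot\|_2$, and $\|\cdot\|_1$ be the operator, Hilbert--Schmidt, and trace norms of a matrix, without normalization. For vectors, $\|\cdot\|$ is the Euclidean norm. The traceless part of a square matrix $B$ is written $B^\circ$.

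\begin{defn}
A $C^1$ map $O$ from $\{M=M^*:\|M\|\le R\}$ to the Hermitian $n\times n$ matrices is {\bf $L$-admissible} if
\[
\|O(M)\|\le L,\qquad \|O(M)-O(M')\|\le L\|M-M'\| .
\]
\end{defn}

Examples are bounded constant matrices, and self-adjoint polynomials in $M$ and bounded constant matrices. In both cases $L$ does not depend on $n$.

For a set $I$ of indices, let $U_I$ be the matrix with columns $u_j$, $j\in I$, and put
\[
P_I=U_IU_I^*,\qquad O_I=U_I^*O(M)U_I,\qquad \av O_I=\frac1{|I|}\Tr O_I .
\]
For a unit vector $q\in\C^n$ we also define
\begin{equation}\label{params}
\omega_I(O)=\sqrt{\frac n{|I|}}\,\|O_I^\circ\|,\qquad
\sigma_I(O)=\frac{\sqrt n}{|I|}\,\|O_I^\circ\|_2,\qquad
s_I=\sqrt{\frac n{|I|}}\,\|P_Iq\| .
\end{equation}
Note that $\sigma_I\le\omega_I$. The argument $O$ is omitted when it is clear. A subscript $k$ stands for the set $\{1,\dots,k\}$.

\subsection{Definition of the bulk regime}

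Without convexity the empirical measure of the eigenvalues need not concentrate. We therefore define the bulk in terms of the sample. Let $m(z)=\frac1n\sum_l(x_l-z)^{-1}$.

\begin{defn}\label{bulk}
Given $\kappa,\eta_0\in(0,1)$, we call $E$ a {\bf bulk energy} if $|E|\le R-\kappa$ and
\[
\kappa\le\im m(E+i\eta)\le1/\kappa\qquad\text{for }\eta_0\le\eta\le1 .
\]
\end{defn}

The number $\eta_0$ will not depend on $n$, so this is a macroscopic condition. Suppose the empirical measure converges, and the limit has a density bounded above and below near a compact interval of $(-R,R)$. Then for a suitable $\kappa$, and any fixed $\eta_0$, that interval eventually consists of bulk energies.

The results for fixed $X$ need only a lower bound on the number of eigenvalues near $E$.

\begin{defn}\label{regular}
Given $E\in[-R,R]$, number the eigenvalues so that $|x_1-E|\le|x_2-E|\le\cdots$. For $n^{1/4}\le k\le n$, the pair $(E,k)$ is {\bf $\Lambda$-regular} if
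\[
|x_l-E|\le\Lambda l/n\qquad\text{for all }l\ge k .
\]
\end{defn}

We use this numbering whenever an energy $E$ has been fixed. If $(E,k)$ is regular, then so is $(E,k')$ for $k'\ge k$.

\subsection{Assumptions and results}

Fix $L,R,\Lambda\ge1$. We assume:
\begin{itemize}
\item[(i)] $\Phi$ is real valued, and its gradient $F$, defined by $d\Phi(M)[H]=\Tr F(M)H$, is $L$-admissible.
\item[(ii)] The observable $O$ is $L$-admissible, and $q$ is a fixed unit vector.
\item[(iii)] On $[-R,R]$, the derivative $V'$ is bounded by $L$ and has Lipschitz constant at most $L$.
\end{itemize}
Assumption (iii) is needed only in Theorem \ref{main} and Proposition \ref{counts}(b). We say that an event holds \emph{with high probability} if it fails with probability at most $Ce^{-cn^{1/8}}$. This property is preserved by intersections of polynomially many events. Our main result is:

\begin{thm}\label{main}
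Assume (i)--(iii). For each $\kappa\in(0,1)$ there is $\eta_0=\eta_0(L,R,\kappa)>0$, and for each $D>0$ there is $C=C(L,R,\kappa,D)$, such that the following holds under \eqref{model} with probability at least $1-Cn^{-D}$. For every $j$ such that $x_j$ is a bulk energy, and for every $l$,
\begin{equation}\label{eth}
\big|\,u_j^*O(M)u_l-\delta_{jl}\av O_{J}\big|\le C\sqrt{\frac{\log n}{n}},
\qquad
|u_j^*q|\le C\sqrt{\frac{\log n}{n}} .
\end{equation}
Here $J$ indexes the $\lceil\sqrt n\,\rceil$ eigenvalues nearest to $x_j$.
\end{thm}

The order $\sqrt{\log n/n}$ is attained by Haar eigenvectors, so it cannot be improved.

\begin{remark}
Consider matrices $M_1,\dots,M_p$ of norm at most $R$, with joint density proportional to $e^{-n\Tr P}$. Here $P$ is any self-adjoint polynomial in the $M_i$ and in bounded sources. Given $M_2,\dots,M_p$, the matrix $M_1$ has a law of the form \eqref{model}, with uniform constants. Thus all our results apply to the eigenvectors of $M_1$, and $O$ may be any self-adjoint polynomial in all the matrices. For a model without cutoff, condition on $\max_i\|M_i\|\le R$ and add the probability of the complementary event to the error.
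\end{remark}

The next two theorems hold for each fixed $X$, so they are independent of $V$.

\begin{thm}\label{fixed}
Assume (i) and (ii), and let $(E,k)$ be $\Lambda$-regular. Let $I\subset\{1,\dots,k\}$, $l>k$, and $t\ge1$. With $\P_X$-probability at least $1-Ce^{-t}-Ce^{-cn^{1/8}}$,
\begin{equation}\label{fixedbound}
\|O_I-\av O_k\|+\|P_IO(M)u_l\|+\|P_Iq\|\le C\left(\sqrt{\frac{|I|+t}{n}}+\frac kn\right).
\end{equation}
The middle term is absent if $k=n$. The constants depend only on $L$ and $\Lambda$.
\end{thm}

\begin{thm}\label{gauss}
Assume (i) and (ii), and let $(E,k)$ be $\Lambda$-regular. Let $I\subset\{1,\dots,k\}$ have $r$ elements.
\begin{itemize}
\item[(a)] Replace $u_1,\dots,u_k$ by a uniformly random orthonormal basis of their span. This changes the joint law of $(u_j)_{j\in I}$ and $(u_l)_{l>k}$ under $\P_X$ by at most
\[
Ck\sqrt{r/n}+Ce^{-cn^{1/8}}
\]
in total variation.
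\item[(b)] Let $\mathsf G$ be an $r\times r$ GUE matrix with $\E|\mathsf G_{jl}|^2=1$, and let $\mathsf z$ be a standard complex Gaussian vector in $\C^r$, both independent of $U$. Let $k\le k'\le n$. For test functions $\varphi$ that are bounded by $1$, together with their derivatives up to order three, each of the differences
\begin{gather*}
\E_X\varphi\big(\sqrt n\,(O_I-\av O_k),\sigma_{k'}\big)-\E_X\varphi(\sigma_{k'}\mathsf G,\sigma_{k'}),\\
\E_X\varphi\big(\sqrt n\,U_I^*q,s_{k'}\big)-\E_X\varphi(s_{k'}\mathsf z,s_{k'})
\end{gather*}
is at most $C_r\big(k/\sqrt n+\sqrt{k'/n}+n^{-1/16}\big)$ in absolute value. With high probability, $\sigma_{k'}\le C$ and $1/C\le s_{k'}\le C$.
\end{itemize}
The constants depend only on $L$ and $\Lambda$, and $C_r$ also on $r$.
\end{thm}

By (a), a whole window of $o(n^{1/3})$ eigenvectors is Haar distributed on its span. A single eigenvector is uniform on the span of $o(\sqrt n)$ neighbors. In (b) one may take $k=\lceil n^{1/4}\rceil$ and $k'=\lfloor\delta n\rfloor$, and let $\delta\to0$ after $n\to\infty$. The model therefore enters the limiting fluctuations only through a variance that is measured on the macroscopic scale. We do not compute this variance, and do not claim that it is deterministic.

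The regularity hypothesis is supplied by the following result.

\begin{prop}\label{counts}
\begin{itemize}
\item[(a)] For any $x_1,\dots,x_n\in[-R,R]$, all but at most $6Rn/\Lambda$ indices $j$ have the property that $(x_j,k)$ is $\Lambda$-regular for every $k\ge n^{1/4}$.
\item[(b)] Assume (i) and (iii), and fix $\kappa$. There are $\eta_0$ and $\Lambda$ such that, with high probability under \eqref{model}, $(E,k)$ is $\Lambda$-regular for every bulk energy $E$ and every $k\ge n^{1/4}$. All constants depend only on $L$, $R$, and $\kappa$.
\end{itemize}
\end{prop}

So Theorems \ref{fixed} and \ref{gauss} cover every bulk eigenvector when $V$ is smooth. For a completely arbitrary $V$ they cover all but a small fraction of the eigenvectors. We do not treat soft edges; Section \ref{threshold} explains why some restriction is necessary.

The proof has two parts. Inside a spectral window, the eigenvectors follow a law like \eqref{PX} in lower dimension. Its effective coupling is governed by the traceless part of the compression of $F$ to the window. Section \ref{macro} shows that this coupling is small on a sufficiently narrow macroscopic window, however large it was at the start. Sections \ref{local} and \ref{iteration} show that, once small, it decays like the square root of the width. The first part uses the Schwinger--Dyson equation on the unitary group \cite{CGM}, with exponential moments in the manner of \cite{Chatterjee}. The second is modeled on the improvement-of-flatness arguments of elliptic regularity theory.

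\section{Initial analysis: macroscopic windows}\label{macro}

Throughout Sections \ref{macro}--\ref{iteration}, $X$ is fixed and probabilities refer to $\P_X$. Unless stated otherwise, constants depend only on $L$ and $\Lambda$. We may assume that $n$ is large, since the statements are trivial for bounded $n$ after enlarging $C$.

\begin{prop}\label{ward}
Let $0<\eta\le1$, and let $I$ be a proper nonempty set of indices with $|x_j-E|\le\eta$ for $j\in I$. For $p\notin I$ put
\[
G=\frac1n\sum_{l\notin I}\frac1{|x_l-E|+\eta},\qquad
\pi_p=\frac1{nG(|x_p-E|+\eta)} ,
\]
and let $\overline O=\sum_{p\notin I}\pi_p\,u_p^*O(M)u_p$. For $t>0$, with probability at least $1-2e^{-t}$,
\begin{equation}\label{wardbound}
\|O_I-\overline O\|\le\frac{12L^2}{G}+16L\sqrt{\frac{|I|+t}{n\eta G}} .
\end{equation}
\end{prop}

\begin{proof}
Put $\pi_p=0$ for $p\in I$, and let
\[
\Pi=\operatorname{diag}(\pi_p),\qquad N=|X-E|+\eta,\qquad T=U^*O(M)U .
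\]
Fix a unit vector $c$ supported in $I$. We estimate
\[
f=c^*Tc-\overline O=\Tr T(cc^*-\Pi).
\]
For anti-Hermitian $\Omega$, let $\partial_\Omega$ be the derivative along $Ue^{s\Omega}$ at $s=0$. Since $\partial_\Omega M=U[\Omega,X]U^*$, admissibility gives
\begin{equation}\label{derivs}
\|\partial_\Omega T-[T,\Omega]\|\le L\|[\Omega,X]\|_1,\qquad
|\partial_\Omega\Phi|\le L\|[\Omega,X]\|_1 .
\end{equation}
For a vector $\xi$ supported outside $I$, let $\Omega(\xi)=\xi c^*-c\xi^*$. This is real linear in $\xi$, and
\begin{equation}\label{omegabounds}
\|\Omega(\xi)\|=\|\xi\|,\qquad
\|[\Omega(\xi),X]\|_1\le2\eta\|\xi\|+2\|(X-E)\xi\|\le4\|N\xi\| .
\end{equation}

We choose $\xi=\Pi Tc=\sum_p\pi_py_pe_p$, where $y_p=e_p^*Tc$. Then
\[
\|N\xi\|\le\frac L{nG},\qquad\|\xi\|\le\frac{L}{n\eta G}.
\]
Invariance of Haar measure gives $\E[\partial_\Omega g+ng\,\partial_\Omega\Phi]=0$ for constant $\Omega$ and every $C^1$ function $g$. Apply this with $(\Omega,g)$ equal to $(\Omega(e_p),e^{\lambda f}\re y_p)$ and to $(\Omega(ie_p),e^{\lambda f}\im y_p)$, where $\lambda$ is real. Summing with the weights $\pi_p$, we get
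\begin{equation}\label{sd}
\E\Big[e^{\lambda f}\big(\mathcal D+n\,\partial_{\Omega(\xi)}\Phi+\lambda\,\partial_{\Omega(\xi)}f\big)\Big]=0,
\end{equation}
where
\[
\mathcal D=\sum_p\pi_p\big(\partial_{\Omega(e_p)}\re y_p+\partial_{\Omega(ie_p)}\im y_p\big).
\]
In \eqref{sd}, $\xi$ is evaluated at the point where the derivative is taken.

For $p\notin I$ and $\zeta\in\{1,i\}$ we have $e_p^*[T,\Omega(\zeta e_p)]c=\zeta(T_{pp}-c^*Tc)$. Using $\sum_p\pi_p=1$, \eqref{derivs}, and \eqref{omegabounds}, we find
\[
|\mathcal D+2f|\le8L\sum_p\pi_pN_{pp}\le\frac{8L}G,\qquad
n|\partial_{\Omega(\xi)}\Phi|\le\frac{4L^2}G .
\]
Since $\|cc^*-\Pi\|_1=2$, we also have
\[
|\partial_{\Omega(\xi)}f|\le2\big(2L\|\xi\|+4L\|N\xi\|\big)\le\frac{12L^2}{n\eta G}.
\]
Hence \eqref{sd} implies
\[
\Big|\frac d{d\lambda}\log\E e^{\lambda f}\Big|\le\frac{6L^2}G+\frac{6L^2|\lambda|}{n\eta G}.
\]
Integrating in $\lambda$ and applying Markov's inequality,
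\[
\P\big(|f|>6L^2/G+u\big)\le2\exp\big(-n\eta Gu^2/(12L^2)\big).
\]
The unit sphere of $\C^I$ has a $\frac14$-net with at most $81^{|I|}\le e^{5|I|}$ points. The norm of a Hermitian matrix is at most twice the largest absolute value of its quadratic form on this net. A union bound with $u^2=12L^2(5|I|+t)/(n\eta G)$ gives \eqref{wardbound}.
\end{proof}

At a regular energy, $G$ diverges logarithmically as $\eta\to0$. This is what removes any need for a small coupling.

\begin{cor}\label{start}
For every $\e_0>0$ there is $\delta=\delta(\e_0,L,\Lambda)\in(0,\e_0^2]$ with the following property. If $(E,k)$ is $\Lambda$-regular and $k\le\delta n$, then
\[
\P(\|O_k^\circ\|>\e_0)\le2e^{-\delta n}.
\]
\end{cor}

\begin{proof}
Apply Proposition \ref{ward} with $I=\{1,\dots,k\}$. If $\Lambda\delta\le\eta<1/3$, its hypothesis holds, and
\[
G\ge\frac1n\sum_{l>k}\frac1{\Lambda l/n+\eta}\ge\frac1\Lambda\log\frac1{3\eta}.
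\]
First choose $\eta$ so that $G\ge1$ and $12L^2/G\le\e_0/4$. Then choose $\delta\le\min(\eta/\Lambda,\e_0^2)$ so that $16L\sqrt{2\delta/\eta}\le\e_0/4$. Take $t=\delta n$ and use $\|O_k^\circ\|\le2\|O_k-\overline O\|$.
\end{proof}

\section{The local problem inside a window}\label{local}

Fix a $\Lambda$-regular pair $(E,k)$, and put
\[
d=\sqrt{k/n},\qquad\Delta=|x_k-E|\le\Lambda d^2 .
\]
Let $\F_k$ be the $\sigma$-field generated by $u_l$, $l>k$. It determines $P_k$. Choose an $\F_k$-measurable $n\times k$ isometry $Q$ onto the range of $P_k$. Then $U_k=QW$ with $W\in U(k)$, and
\[
M=\widehat M+QW(X_k-E)W^*Q^*,\qquad
\widehat M=EP_k+\sum_{l>k}x_lu_lu_l^* ,
\]
where $X_k=\operatorname{diag}(x_1,\dots,x_k)$. The matrix $\widehat M$ is $\F_k$-measurable, has norm at most $R$, and satisfies $\|M-\widehat M\|\le\Delta$. Setting $\widehat O=Q^*O(\widehat M)Q$, we therefore have
\begin{equation}\label{freeze}
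\|O_k^\circ-W^*\widehat O^\circ W\|\le2L\Delta .
\end{equation}
Define $\widehat F$ in the same way. The effective coupling of the window is the $\F_k$-measurable number
\begin{equation}\label{gamma}
\gamma=\frac{2n\Delta}{k}\big(\|\widehat F^\circ\|+L\Delta\big)\le C\big(d\,\omega_k(F)+d^2\big).
\end{equation}

\subsection{Comparison with Haar measure}

Let $\nu$ be Haar measure on $U(k)$, with the Hilbert--Schmidt metric. We use the following consequence of the logarithmic Sobolev inequality on $U(k)$; see \cite{MM}. There is an absolute constant $C$ such that every real function $g$ with Lipschitz constant $b$ satisfies
\begin{equation}\label{conc}
\int\exp\Big(g-\int g\,d\nu\Big)\,d\nu\le e^{Cb^2/k}.
\end{equation}

\begin{lemma}\label{compare}
Condition on $\F_k$, and let $Y$ be a $k\times r$ isometry. If an event $\mathcal A$ depends only on $WY$, or only on $W^*Y$, then
\[
\P(\mathcal A\mid\F_k)\le e^{C\gamma^2kr}\,\nu(\mathcal A)^{1/2},\qquad
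|\P(\mathcal A\mid\F_k)-\nu(\mathcal A)|\le C\gamma\sqrt{kr},
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The conditional density $p(W)$ with respect to $\nu$ is proportional to $e^{n\Phi(M)}$. Along $e^{s\Omega}W$, the derivative of $\log p$ is
\[
n\Tr\Big(Q^*F(M)Q\,\big[\Omega,\,W(X_k-E)W^*\big]\Big).
\]
The commutator is traceless and has trace norm at most $2\Delta\|\Omega\|_1$. The matrix $Q^*F(M)Q$ is within $\|\widehat F^\circ\|+L\Delta$ of a scalar. So the derivative is at most $\gamma k\|\Omega\|_1$ in absolute value. The same bound holds along $We^{s\Omega}=e^{sW\Omega W^*}W$. It therefore also holds for the density of $W^*$, and it suffices to treat $WY$.

Let $\rho(W)$ be the average of $p(WS)$ over the subgroup $\{S\in U(k):SY=Y\}$. Then $\rho$ is a function of $Z=WY$, and $\P(\mathcal A\mid\F_k)=\int_{\mathcal A}\rho\,d\nu$. The derivative of $\log\rho$ along $e^{s\Omega}W$ is again bounded by $\gamma k\|\Omega\|_1$. It depends only on $\Omega Z$, so we may replace $\Omega$ by
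\[
\Omega'=\Omega-(1-ZZ^*)\Omega(1-ZZ^*).
\]
This matrix has rank at most $2r$, whence $\|\Omega'\|_1\le\sqrt{2r}\,\|\Omega\|_2$. Thus $\log\rho$ has Lipschitz constant at most $C\gamma k\sqrt r$.

By Jensen's inequality $\int\log\rho\,d\nu\le0$, so \eqref{conc} gives $\int\rho^2d\nu\le e^{C\gamma^2kr}$. Both claims follow from the Cauchy--Schwarz inequality. The second uses $\min\{1,(e^u-1)^{1/2}\}\le C\sqrt u$.
\end{proof}

\subsection{Passing to a smaller window}

\begin{prop}\label{step}
Let $I\subset\{1,\dots,k\}$ be nonempty, let $t\ge1$, and put
\[
\theta=|I|/k,\qquad\e=d\,\omega_k(F)+d^2+\sqrt{t/k}.
\]
Let $v\in\C^n$ be $\F_k$-measurable. With probability at least $1-Ce^{-t}$,
\begin{align}
\|O_I-\av O_k\|&\le Cd\Big[(\sqrt\theta+\e)(\sigma_k+d)+(\theta+\e^2)(\omega_k+d)+d\Big],\label{stepa}\\
|\sigma_I-\sigma_k|&\le C\theta^{-1/2}\big[\e(\omega_k+d)+d\big],\label{stepb}\\
\big|\,\|P_Iv\|-\sqrt\theta\,\|P_kv\|\,\big|&\le C\e\,\|P_kv\| .\label{stepc}
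\end{align}
Here $\sigma$ and $\omega$ refer to $O$, and $C$ does not depend on $\theta$.
\end{prop}

\begin{proof}
Condition on $\F_k$. Put $r=|I|$ and $B=\widehat O^\circ$, and let $B_I$ be the $I\times I$ block of $W^*BW$. By \eqref{gamma} and \eqref{freeze},
\begin{equation}\label{Bsize}
\gamma+\sqrt{t/k}\le C\e,\qquad
\|B\|\le Cd(\omega_k+d),\qquad
\Big|\frac{\sqrt n}k\|B\|_2-\sigma_k\Big|\le Cd ,
\end{equation}
and
\begin{equation}\label{Bblock}
\|O_I-\av O_k-B_I\|\le Cd^2 .
\end{equation}

For a uniform unit vector $y\in\C^k$ and $u>0$,
\begin{equation}\label{bernstein}
|y^*By|\le C\big(\sqrt u\,\|B\|_2+u\|B\|\big)/k
\end{equation}
except with probability $Ce^{-u}$. To see this, write $y=g/\|g\|$ with $g$ standard Gaussian. Since $B$ is traceless, $g^*Bg$ is a weighted sum of independent centered exponential variables, and Bernstein's inequality applies. Moreover $\|g\|^2\ge k/2$ except with probability $e^{-ck}$. This proves \eqref{bernstein} for $u\le ck$, and for larger $u$ it is trivial.

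Apply \eqref{bernstein} to $y=Wc$, with $c$ in a $\frac14$-net of the unit sphere of $\C^I$ and $u=C(r+t+\gamma^2k)$. Each of these events depends on a single vector $Wc$. Lemma \ref{compare} and a union bound give, except with probability $Ce^{-t}$,
\[
\|B_I\|\le C(\sqrt\theta+\e)\|B\|_2/\sqrt k+C(\theta+\e^2)\|B\| .
\]
With \eqref{Bsize} and \eqref{Bblock} this proves \eqref{stepa}.

Next, $\|B_I^\circ\|_2$ is a $2\|B\|$-Lipschitz function of $W$ that depends on $r$ columns. Conjugation acts irreducibly on the traceless Hermitian matrices, so
\[
\int\|B_I^\circ\|_2^2\,d\nu=\frac{r^2-1}{k^2-1}\,\|B\|_2^2 .
\]
The square root of this fraction is within $1/k$ of $\theta$. By \eqref{conc}, the $\nu$-variance of $\|B_I^\circ\|_2$ is at most $C\|B\|^2/k$. Its $\nu$-mean is therefore within $C\|B\|/\sqrt k$ of $\theta\|B\|_2$. By \eqref{conc} again, a deviation of $C\|B\|\sqrt{u/k}$ from the mean has $\nu$-probability at most $2e^{-u}$. Take $u=C(t+\gamma^2kr)$ and apply Lemma \ref{compare}. Except with probability $Ce^{-t}$,
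\[
\big|\,\|B_I^\circ\|_2-\theta\|B\|_2\big|\le C\e\sqrt r\,\|B\| .
\]
By \eqref{Bblock} we may replace $B_I^\circ$ by $O_I^\circ$ at a cost of $Cd^2\sqrt r$. Multiplying by $\sqrt n/r$ and using $\sqrt{n/r}=1/(d\sqrt\theta)$ gives \eqref{stepb}.

Finally, put $y=Q^*v$, so that $\|y\|=\|P_kv\|$. Then $\|P_Iv\|$ is the norm of the part of $W^*y$ indexed by $I$. It is $\|y\|$-Lipschitz in $W$, it depends on the single vector $W^*y$, and its mean square under $\nu$ is $\theta\|y\|^2$. The preceding argument, with $u=C(t+\gamma^2k)$, gives \eqref{stepc}.
\end{proof}

\section{The error analysis}\label{iteration}

We now iterate Proposition \ref{step}. The point is to avoid losing a constant factor at each scale. This is possible because $\sigma$ changes only by a summable error, while $\omega$ is contracted up to a multiple of $\sigma$.

\begin{prop}\label{bounded}
If $(E,k)$ is $\Lambda$-regular, then with high probability
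\[
\omega_k(O)\le C,\qquad\omega_k(F)\le C,\qquad1/C\le s_k\le C .
\]
\end{prop}

\begin{proof}
We first treat $k\ge\delta'n$ for a fixed $\delta'>0$. The upper bounds are then trivial. For the lower bound use Lemma \ref{compare} for the window of all $n$ indices, where $\gamma\le C$. Under Haar measure $\|P_kq\|^2$ has a beta distribution, and it is at most $u<1$ with probability at most $2^nu^k$. Hence
\[
\P(\|P_kq\|^2\le u)\le e^{Cn}u^{\delta'n/2}\le e^{-n}
\]
for a sufficiently small constant $u$.

For smaller $k$ we use windows of sizes $k_i=k\theta^{i-p}$, $0\le i\le p$, where $1/\theta$ is an integer. We take $p$ so that $\theta\delta n<k_0\le\delta n$. The constants $\theta$ and $\delta$ are chosen below. Put $d_i=\sqrt{k_i/n}$. Let $\omega^{(i)}$ and $\sigma^{(i)}$ be the larger of the values of $\omega_{k_i}$ and of $\sigma_{k_i}$ for the two observables $O$ and $F$.

Apply Proposition \ref{step} at each scale to $O$, to $F$, and to $v=q$, with $t=n^{1/8}$. Since $k_i\ge n^{1/4}$, we may use
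\[
\e_i=d_i\omega^{(i)}+d_i+k_i^{-1/4}
\]
in place of $\e$. With high probability, for all $i<p$,
\begin{align}
\omega^{(i+1)}&\le C_1\Big[\Big(1+\frac{\e_i}{\sqrt\theta}\Big)(\sigma^{(i)}+d_i)
+\Big(\sqrt\theta+\frac{\e_i^2}{\sqrt\theta}\Big)(\omega^{(i)}+d_i)+\frac{d_i}{\sqrt\theta}\Big],\label{reca}\\
\sigma^{(i+1)}&\le\sigma^{(i)}+C_1\theta^{-1/2}\big[\e_i(\omega^{(i)}+d_i)+d_i\big],\label{recb}\\
|s_{k_{i+1}}-s_{k_i}|&\le C_1\theta^{-1/2}\e_i\,s_{k_i} ,\label{recc}
\end{align}
where $C_1\ge1$ does not depend on $\theta$ or $\delta$.

Set $K=8C_1$ and choose $\theta$ with $\sqrt\theta\,(K+1)\le\frac12$. Put
\[
\alpha=\frac{\sqrt\theta}{2C_1(K+1)},\qquad\e_0=\frac{\alpha}{4(K+2)} .
\]
Let $\delta$ be given by Corollary \ref{start}, and let $S=\e_0/d_0$. Then $1\le S\le\e_0/\sqrt{\theta\delta}$. By the corollary, $\sigma^{(0)}\le\omega^{(0)}\le S$ with high probability. We claim that
\begin{equation}\label{claim}
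\sigma^{(i)}\le2S,\qquad\omega^{(i)}\le KS\qquad(0\le i\le p).
\end{equation}

Suppose this holds up to $i$. Since $d_j=\theta^{j/2}d_0$ and $d_0\le\e_0$,
\begin{equation}\label{summable}
\sum_{j\le i}(\e_j+d_j)\le2(K+2)\e_0+2n^{-1/16}\le\alpha
\end{equation}
for large $n$. Summing \eqref{recb} gives
\[
\sigma^{(i+1)}\le S+C_1\theta^{-1/2}\alpha(K+1)S\le2S .
\]
The three terms in the bracket in \eqref{reca} are at most $6S$, $S$, and $S$. Hence $\omega^{(i+1)}\le8C_1S=KS$, which proves \eqref{claim}.

By \eqref{recc} and \eqref{summable}, $\frac12s_{k_0}\le s_k\le2s_{k_0}$. The first paragraph, with $\delta'=\theta\delta$, bounds $s_{k_0}$ on both sides.
\end{proof}

The variances are therefore essentially independent of the scale, and the same argument controls distant matrix elements.

\begin{prop}\label{stable}
Let $(E,k)$ be $\Lambda$-regular, $k\le k'\le n$, and $l>k$. With high probability,
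\begin{gather}
|\sigma_k-\sigma_{k'}|+|s_k-s_{k'}|\le C\big(\sqrt{k'/n}+n^{-1/16}\big),\label{variances}\\
\|P_kO(M)u_l\|\le C\sqrt{k/n}.\label{far}
\end{gather}
\end{prop}

\begin{proof}
Join $k'$ to $k$ by the window sizes $\min(2^ik,k')$, and apply Proposition \ref{step} to consecutive windows with $t=n^{1/8}$. Now $\theta\ge\frac12$. By Proposition \ref{bounded}, a step that starts from a window of size $h$ has
\[
\e+d\le C\big(\sqrt{h/n}+h^{-1/4}\big).
\]
The sum of these numbers along the chain is at most $C(\sqrt{k'/n}+n^{-1/16})$. Summing \eqref{stepb} and \eqref{stepc} gives \eqref{variances}.

For \eqref{far}, use the same chain with $k'=l-1$, and put $b_h=\sqrt{n/h}\,\|P_hO(M)u_l\|$. We have
\[
\|P_{l-1}O(M)u_l\|\le\|O_l^\circ\|\le C\sqrt{l/n},
\]
so $b_{l-1}\le C$. In a window of size $h<l$, the vector $v=O(\widehat M)u_l$ is $\F_h$-measurable and is within $Cd^2$ of $O(M)u_l$. Thus \eqref{stepc} gives, for $I\subset\{1,\dots,h\}$,
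\begin{equation}\label{farstep}
\|P_IO(M)u_l\|\le(\sqrt\theta+C\e)\,d\,(b_h+Cd)+Cd^2 .
\end{equation}
At each step of the chain, $b_h$ is therefore replaced by at most $(1+C\e)(b_h+Cd)$. Since the sum of the $\e$ and $d$ is bounded, $b_k\le C$.
\end{proof}

\section{The eigenvectors in the bulk}

\subsection{Proof of Theorems \ref{main} and \ref{fixed}}

\begin{proof}[Proof of Theorem \ref{fixed}]
Apply Proposition \ref{step} once more, with the given $I$ and $t$. By Proposition \ref{bounded}, with high probability $\e\le Cd+\sqrt{t/k}$, and so
\[
d(\sqrt\theta+\e)\le C\Big(\sqrt{(|I|+t)/n}+k/n\Big).
\]
The bound on $\|P_Iq\|$ follows from \eqref{stepc}. The bound on $\|P_IO(M)u_l\|$ follows from \eqref{far} and \eqref{farstep}. If $t\le k$, then $\e\le C$, and \eqref{stepa} gives the bound on $\|O_I-\av O_k\|$. If $t>k$, we use instead
\[
\|O_I-\av O_k\|\le\|O_k^\circ\|\le C\sqrt{t/n}. \qedhere
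\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{counts}(b), proved in the appendix, we may condition on a spectrum for which all bulk energies are regular. For each bulk eigenvalue $x_j$, apply Theorem \ref{fixed} with
\[
E=x_j,\qquad k=\lceil\sqrt n\,\rceil,\qquad t=(D+2)\log n .
\]
Take $I=\{j,l\}$ if $l$ belongs to the window, and $I=\{j\}$ otherwise. A union bound over $j$ and $l$ gives \eqref{eth}.
\end{proof}

\subsection{Proof of Theorem \ref{gauss}}

\begin{proof}
By \eqref{gamma}, \eqref{Bsize}, and Proposition \ref{bounded}, the $\F_k$-measurable event
\begin{equation}\label{good}
\gamma\le Cd,\qquad\|\widehat O^\circ\|\le Cd,\qquad s_k\le C
\end{equation}
holds with high probability. Let $Y$ select the columns indexed by $I$. On \eqref{good}, Lemma \ref{compare} shows that the conditional law of $WY$ is within $Cd\sqrt{kr}=Ck\sqrt{r/n}$ of the uniform law. This proves (a).

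For (b), put $B=\widehat O^\circ$ and $\widehat\sigma=\sqrt n\,\|B\|_2/k$. We make three replacements, each of which costs no more than the stated error.
\begin{itemize}
\item By \eqref{Bblock}, replace $\sqrt n(O_I-\av O_k)$ by $\sqrt n\,B_I$.
\item By \eqref{Bsize} and \eqref{variances}, replace $\sigma_{k'}$ and $s_{k'}$ by the $\F_k$-measurable numbers $\widehat\sigma$ and $s_k$.
\item Condition on $\F_k$, assume \eqref{good}, and replace $WY$ by a uniformly random $k\times r$ isometry.
\end{itemize}
Such an isometry can be written as $k^{-1/2}ZH^{-1/2}$. Here $Z$ is a $k\times r$ matrix of independent standard complex Gaussians, and $H=Z^*Z/k$ satisfies $\E\|H-1\|^2\le C_r/k$.

By unitary invariance we may take $B$ diagonal. Write $kb_1,\dots,kb_k$ for the eigenvalues of $\sqrt n\,B$. Then
\[
\sum_pb_p=0,\qquad\sum_pb_p^2=\widehat\sigma^2\le C,\qquad\max_p|b_p|\le C/\sqrt k .
\]
If $z_p$ denotes the $p$th row of $Z$, we obtain
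\[
\sqrt n\,B_I=H^{-1/2}\Big(\sum_pb_p(z_p^*z_p-1)\Big)H^{-1/2}.
\]
Removing the factors $H^{-1/2}$ changes the expectation of $\varphi$ by at most $C_r/\sqrt k$. The matrices $z_p^*z_p-1$ are independent and centered, with the same covariance as $\mathsf G$. Replace them one at a time by independent copies of $\mathsf G$. Taylor's formula bounds the total error by $C_r\sum_p|b_p|^3\le C_r/\sqrt k$, and the resulting sum has the law of $\widehat\sigma\mathsf G$.

Similarly,
\[
\sqrt n\,U_I^*q=\sqrt{n/k}\;H^{-1/2}Z^*Q^*q,
\]
and $\sqrt{n/k}\,Z^*Q^*q$ has the law of $s_k\mathsf z$. Since $k^{-1/2}\le n^{-1/8}$, both estimates follow. The bounds on $\sigma_{k'}$ and $s_{k'}$ are contained in Proposition \ref{bounded}.
\end{proof}

\subsection{Connection to the critical source in \cite{BBLP}}\label{threshold}

Proposition \ref{ward} requires no regularity. Suppose only that the empirical measure converges weakly to $\mu$, and that
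\begin{equation}\label{diverge}
\int\frac{\mu(dx)}{|x-E|}=\infty .
\end{equation}
Let $I$ be any set of $o(n)$ indices whose eigenvalues tend to $E$. As $n\to\infty$, the number $G$ tends to $\int(|x-E|+\eta)^{-1}\mu(dx)$, which is arbitrarily large for small $\eta$. Hence \eqref{wardbound} gives $\|O_I^\circ\|\to0$ in probability, for every admissible interaction and observable.

At the rightmost soft edge the integral in \eqref{diverge} is finite. In the small-rank model of \cite{BBLP} its value there is exactly the critical source strength $a_c$. For quadratic $V$ and $A=aqq^*$ with $a>a_c$, the top eigenvector has a nonvanishing overlap with $q$ \cite{BGN}, so it is not delocalized. Thus the integral that sets the threshold for outliers also controls the first step of our argument. In the bulk it is infinite, and no bounded source is strong enough to localize an eigenvector.

\appendix

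\section{The regularity of bulk energies}

\subsection{Proof of Proposition \ref{counts}(a)}

If $x_j$ is exceptional, there is $l$ such that the interval of radius $h=\Lambda l/n$ about $x_j$ contains fewer than $l=nh/\Lambda$ eigenvalues. Necessarily $h<2R$, so this interval lies in $[-3R,3R]$. From these intervals extract a subfamily with the same union in which no point is covered more than twice. Its radii sum to at most $6R$, so it contains at most $6Rn/\Lambda$ eigenvalues. \qed

\subsection{Proof of Proposition \ref{counts}(b)}

We use a loop equation \cite{Johansson} at successively smaller scales, as is done for log-gases in \cite{BEY}. The new input is that Proposition \ref{bounded} makes the force on the eigenvalues H\"older continuous. In this subsection constants may depend on $L$, $R$, and $\kappa$, and probabilities refer to \eqref{model}.

\begin{lemma}\label{poisson}
Let $0<b<1$, $0<\eta_1\le1$, and $|E|\le R$. Suppose that $b\le\im m(E+i\eta)\le1/b$ for $\eta_1\le\eta\le1$. Let $\mathcal N(h)=\#\{l:|x_l-E|\le h\}$. Then
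\[
\mathcal N(h)\le2nh/b\quad(h\ge\eta_1),\qquad
|x_l-E|\le\Lambda l/n\quad(l\ge n\eta_1),
\]
where $\Lambda$ depends only on $b$ and $R$.
\end{lemma}

\begin{proof}
The first bound follows from $\im m(E+ih)\ge\mathcal N(h)/(2nh)$, and is trivial for $h\ge1$. Put $K=16/b^2$. By the first bound and a dyadic decomposition, the eigenvalues farther than $K\eta$ from $E$ contribute at most $8/(bK)=b/2$ to $\im m(E+i\eta)$. Hence $\mathcal N(K\eta)\ge bn\eta/2$ for $\eta_1\le\eta\le1$. Take $\eta=2l/(bn)$ if this is at most $1$. Otherwise use $|x_l-E|\le2R\le4Rl/(bn)$.
\end{proof}

The symmetric joint density $p$ of the eigenvalues on $[-R,R]^n$ satisfies
\[
\partial_l\log p=\sum_{j\ne l}\frac2{x_l-x_j}+nv_l,\qquad
v_l=\E_X[u_l^*F(M)u_l]-V'(x_l).
\]
Proposition \ref{bounded} and assumption (iii) give
\begin{equation}\label{holder}
|v_l-v_1|\le C\sqrt{k/n}\qquad\text{if $(E,k)$ is $\Lambda$-regular and $l\le k$},
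\end{equation}
where $C$ depends on $L$ and $\Lambda$.

Fix $E$ with $|E|\le R-\kappa$. Let $\chi$ be a smooth cutoff, with values in $[0,1]$, that equals $1$ within distance $\kappa/2$ of $E$ and vanishes at distance $\kappa$ and beyond. For $z=E+i\eta$ define
\begin{gather*}
\phi(x)=\frac{\eta\,\chi(x)}{(x-z)^2},\qquad\zeta=\frac1n\sum_l\phi(x_l),\\
h=\sup_{\eta\le\eta'\le1}\operatorname{dist}\big(\im m(E+i\eta'),[\kappa/2,2/\kappa]\big).
\end{gather*}
The function $\phi(x)-\eta(x-z)^{-2}$ and its derivative are bounded by $C\eta$. Consequently $\zeta=\eta m'(z)+\mathcal O(\eta)$, and
\begin{equation}\label{loop}
\frac1{n^2}\sum_{j,l}\frac{\phi(x_j)-\phi(x_l)}{x_j-x_l}=-2m(z)\zeta+\mathcal O\big(\eta(1+|m(z)|)\big),
\end{equation}
where a diagonal term means $\phi'(x_l)$.

\begin{lemma}\label{flat}
If $\eta_0$ is sufficiently small and $n^{-3/4}\le\eta\le\eta_0$, then
\[
\P\big(h=0,\ |\zeta|\ge\eta^{1/4}\big)\le Ce^{-cn^{1/8}} .
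\]
\end{lemma}

\begin{proof}
Put $\tau=\eta^{1/4}$, so that $(n\eta\tau)^2\ge n^{1/8}$. We may assume $\tau\le\kappa/2$. Let
\[
f=\min(|\zeta|,\tau)-h,\qquad\xi_l=\im\big(\bar\zeta\,\phi(x_l)\big)/|\zeta| .
\]
The vector field $\xi$ satisfies $\sum_l\xi_l=0$, and $\xi_l$ vanishes when $x_l=\pm R$.

We estimate its divergence on the set $\{f>\tau/2\}$. There $|\zeta|>\tau/2$, and Lemma \ref{poisson} applies with $b=\kappa/4$ and $\eta_1=\eta$. In particular,
\[
\frac1n\sum_l|\phi(x_l)|\le\im m(z)\le C,\qquad
|m(z)|^2\le\frac{\im m(z)}\eta\le\frac C\eta .
\]
Number the eigenvalues by their distance from $E$. Lemma \ref{poisson} gives $l\le Cn(|x_l-E|+\eta)$, so \eqref{holder} with $k=\max(l,\lceil n\eta\rceil)$ yields
\[
|v_l-v_1|\le C(|x_l-E|+\eta)^{1/2}.
\]
Using $\sum_l\xi_l=0$ and a dyadic decomposition,
\[
\Big|\sum_lv_l\xi_l\Big|\le C\sum_l\frac{\eta\,(|x_l-E|+\eta)^{1/2}}{|x_l-z|^2}\le Cn\sqrt\eta .
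\]
Since $|\phi'|\le C\eta^{-2}$, differentiating the factor $\bar\zeta/|\zeta|$ contributes at most $C\eta^{-2}/|\zeta|$ to $\sum_l\partial_l\xi_l$. Together with \eqref{loop}, these bounds give
\[
\sum_l\big(\partial_l\xi_l+\xi_l\,\partial_l\log p\big)
\le n^2\Big(-2|\zeta|\im m(z)+C\sqrt\eta+\frac C{(n\eta)^2\tau}\Big)
\le-\frac\kappa8\,n^2\tau
\]
for small $\eta_0$ and large $n$.

On the same set, the derivatives along $\xi$ of $\zeta$, and of $m(E+i\eta')$ for $\eta'\ge\eta$, are at most $C\eta^{-2}$. The same is therefore true of the Lipschitz function $f$, almost everywhere. For $\tau/2\le a\le\tau$, integrate by parts against $(f-a)_+$. With $T(a)=\E(f-a)_+$, we obtain
\[
\frac\kappa8\,n^2\tau\,T(a)\le\frac C{\eta^2}\,\P(f>a)=-\frac C{\eta^2}\,T'(a)
\]
for almost every $a$. Since $T(\tau/2)\le\tau/2$, it follows that
\[
\P(f=\tau)\le\frac4\tau\,T(3\tau/4)\le2e^{-c(n\eta\tau)^2}.
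\]
The event $\{f=\tau\}$ is the one in the statement.
\end{proof}

To finish the proof, apply Lemma \ref{flat} to all $\eta$ in a grid of mesh $n^{-3}$ in $[n^{-3/4},\eta_0]$ that contains $\eta_0$. With high probability none of its events occurs. Suppose in addition that $E$ is a bulk energy. Let $\eta_1$ be the least number in $[n^{-3/4},\eta_0]$ such that
\[
\kappa/2\le\im m(E+i\eta)\le2/\kappa\qquad\text{for }\eta_1\le\eta\le1 .
\]
At grid points $\eta\ge\eta_1$ we have $h=0$, and hence $|m'(E+i\eta)|\le C\eta^{-3/4}$. Since $|m''|\le2\eta^{-3}$, this bound extends to all of $[\eta_1,\eta_0]$. Integrating,
\[
|m(E+i\eta_1)-m(E+i\eta_0)|\le C\eta_0^{1/4}\le\kappa/4
\]
for small $\eta_0$. Thus $\im m(E+i\eta_1)$ lies strictly between $\kappa/2$ and $2/\kappa$, which forces $\eta_1=n^{-3/4}$. By Lemma \ref{poisson}, $(E,k)$ is regular for all $k\ge n^{1/4}$.

Finally, apply this conclusion with $\kappa/2$ in place of $\kappa$ to a grid of energies of mesh $n^{-3}$. For large $n$, the grid point nearest to a bulk energy is a bulk energy with parameter $\kappa/2$. Moving $E$ by $n^{-3}$ changes the $l$th smallest distance to an eigenvalue by at most $n^{-3}$. So all bulk energies are regular, after increasing $\Lambda$ by one. \qed

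\end{document}
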